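\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[all]{xy}

\newcommand{\br}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\newtheorem*{defn*}{Definition}
\newtheorem*{rmk*}{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
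\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\CoInd}{CoInd}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\title[Finite resolutions of the $K(n)$-local sphere]{Finite resolutions of the $K(n)$-local sphere at all heights and primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_n$ be Morava $E$-theory of height $n$ at a prime $p$. We show that, for every $n$ and $p$, the $K(n)$-local sphere has a resolution of length $n^2$ by finite products of spectra $E_n^{hF}$, where $F$ is a finite subgroup of the extended Morava stabilizer group. This length is the least possible, and the resolution comes from a finite tower of pullbacks of commutative $S$-algebras. We also construct self-dual resolutions at every height. In particular, for $p$ odd there is a cofiber sequence $DQ \to S_{K(n)} \to Q$, where $Q$ is built in $\lfloor n^2/2 \rfloor$ steps from summands of such products. These results extend the height two theorems of Goerss, Henn, Mahowald, and Rezk and of Behrens. They follow from finiteness and duality theorems for discrete $G$-spectra, where $G$ is a compact $p$-adic analytic group.
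\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{GHMR}, Goerss, Henn, Mahowald, and Rezk assemble the $K(2)$-local sphere at the prime $3$, in four steps, from homotopy fixed point spectra of finite groups. Let $E_n$ be Morava $E$-theory for the Honda formal group over $\FF_{p^n}$, and let $\GG_n = \MS_n \rtimes \mathrm{Gal}(\FF_{p^n}/\FF_p)$ be the extended Morava stabilizer group. By work of Devinatz and Hopkins \cite{DH}, Rognes \cite{Rognes}, and Behrens and Davis \cite{BD}, the spectrum $E_n$ is the localization of a profinite $\GG_n$-Galois extension of the $K(n)$-local sphere $S_{K(n)}$. Every closed subgroup $H$ has a homotopy fixed point spectrum $E_n^{hH}$, and
$$ S_{K(n)} \simeq E_n^{h\GG_n}. $$
The spectra $E_n^{hF}$ with $F$ finite are far more accessible than $S_{K(n)}$, and one would like to recover $S_{K(n)}$ from them by a finite process.

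\begin{defn*}[Finite resolution]
A \emph{tower of length $k$} for a $K(n)$-local spectrum $Q$ is a sequence of maps
$$ Q = Q_k \to Q_{k-1} \to \cdots \to Q_0 \to Q_{-1} = \ast. $$
Its \emph{layers} $\cE^s$ are defined by the fiber sequences $\Sigma^{-s}\cE^s \to Q_s \to Q_{s-1}$. The tower is a \emph{resolution} if the resulting sequence
$$ \ast \to Q \to \cE^0 \to \cE^1 \to \cdots \to \cE^k \to \ast $$
is exact on the Morava modules $\pi_*(E_n \wedge -)_{K(n)}$.
\end{defn*}

A resolution of $S_{K(n)}$ gives, for every spectrum $X$, a spectral sequence with finitely many columns
$$ E_1^{s,t} = \pi_t (\cE^s \wedge X)_{K(n)} \Rightarrow \pi_{t-s} X_{K(n)}. $$
At height two these spectral sequences underlie much of what is known about chromatic splitting, Picard groups, and duality (see the surveys \cite{BB, HennMini}).

Resolutions by the spectra $E_n^{hF}$, their suspensions, and their summands are known in the following cases. For $n = 1$ there is the fiber sequence defining the $J$-spectrum. Henn \cite{Henn} treated the case where $p-1$ does not divide $n$, and the case $n = p-1$ with $p$ odd. The case $n = p = 2$ is the subject of \cite{Beaudry, BG, HennCent, BBH}. For $p$ odd and $n = k(p-1)$ with $k$ prime to $p$, Henn constructed algebraic resolutions of the trivial $\GG_n$-module. The obstructions to realizing an algebraic resolution lie in the homotopy groups of the function spectra $F(E_n^{hF}, E_n^{hF'})$. These spectra are identified in \cite{GHMR, BD}, but their homotopy groups are unknown at most heights. To our knowledge, the existence problem has remained open in general; this includes all even heights $n \ge 4$ at the primes $2$ and $3$.

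We solve this problem for all $n$ and $p$. Neither suspensions nor summands are needed, and the tower is multiplicative.

\begin{thm*}[\ref{thm:main}]
For every $n \ge 1$ and every prime $p$, the spectrum $S_{K(n)}$ has a resolution $\{Q_s\}$ of length $n^2$ in which each layer $\cE^s$ is a finite product of spectra $E_n^{hF}$, with $F$ a finite $p$-subgroup of $\GG_n$. The stages fit into homotopy pullback squares of commutative $S$-algebras
$$
\xymatrix{
Q_s \ar[r] \ar[d] & \cE^s \ar[d] \\
Q_{s-1} \ar[r] & F(S^{s-1}_+, \cE^s).
}
$$
\end{thm*}

No shorter resolution of this kind exists (Proposition~\ref{prop:optimal}). If summands are allowed, then $E_n^{hH}$ has a finite resolution for every closed subgroup $H$ (Theorem~\ref{thm:closed}).

The resolution of \cite{GHMR} has a further property: it begins with $E_2^{hG_{24}}$, ends with $\Sigma^{48}E_2^{hG_{24}}$, and is symmetric about its middle term. Behrens \cite{Behrens}, following suggestions of Mahowald and Hopkins, explained this by showing that the $K(2)$-local sphere at $3$ is an extension of a spectrum with a tower of length two by its Spanier-Whitehead dual. We show that this phenomenon occurs at every height. Let
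$$ A = S_{K(n)} \quad \text{if $p$ is odd}, \qquad A = E_n^{h\MS_n} \quad \text{if $p = 2$}, $$
and write $D = F_A(-,A)$. Thus at $p = 2$ we omit the Galois group, as is done in \cite{BG}.

\begin{thm*}[\ref{thm:dual}]
Let $n \ge 2$ and $d = n^2$.
\begin{enumerate}
\item The spectrum $A$ has a resolution $\{Q_s\}$ of length $d$ whose layers satisfy
$$ \cE^{d-s} \simeq \Sigma^{d} D\cE^s. $$
For $s \le d/2$, the layer $\cE^s$ is a summand of a finite product of spectra $E_n^{hF}$ with $F$ finite. For $s < d/2$, the fiber of $A \to Q_{d-1-s}$ is the dual of $A \to Q_s$.
\item If $p$ is odd, there is a cofiber sequence
$$ DQ \xrightarrow{D\eta} S_{K(n)} \xrightarrow{\eta} Q, $$
where $Q$ has a tower of length $\lfloor d/2 \rfloor$ whose layers are summands of finite products of spectra $E_n^{hF}$ with $F$ finite.
\end{enumerate}
\end{thm*}

\begin{rmk*}
For $n = 2$ and $p = 3$ one has $\Sigma^4 DE_2^{hG_{24}} \simeq \Sigma^{48}E_2^{hG_{24}}$ \cite{Behrens}, so (1) is the pattern found in \cite{GHMR}. The duals of the spectra $E_n^{hF}$ at other heights are studied in \cite{BGHS, Clausen}. Our theorems are existence theorems. We do not compute the multiplicities of the factors in the layers, and we do not give $Q$ a ring structure or a modular interpretation.
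\end{rmk*}

The proofs involve no calculation of the homotopy groups of $E_n^{hF}$. We resolve the unit object in the category of discrete $\GG_n$-spectra, where connectivity arguments are available, and bring in $E_n$ only at the end. The guiding idea is that a compact $p$-adic analytic group of dimension $d$ behaves like the fundamental group of a closed aspherical $d$-orbifold. The first theorem corresponds to a cell decomposition of this orbifold, with attaching maps that exist only after $p$-completion. The second corresponds to a splitting into two handlebodies, which we obtain by algebraic surgery. Surgery is possible because, for the Morava stabilizer group, the singular set has at most half the total dimension.

Several ingredients come from earlier work. Symonds \cite{Symonds} constructed finite dimensional complexes of permutation modules for profinite groups of finite virtual cohomological dimension, and studied their finite generation. Section~\ref{sec:coeff} is a version of that theory with the length bound and the freeness that we need. Its methods are those of Serre, Brown, and L\"uck for discrete groups \cite{SerreDisc, Brown, Luck}. The dual of the free orbit is computed as in \cite{Strickland, BGHS}. The Lagrangian from which we start the surgery is an equivariant form of one found by Behrens \cite{Behrens}, and algebraic surgery is due to Ranicki \cite{Ranicki}.

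In Section~\ref{sec:chains}, we associate chain complexes to discrete $G$-spectra. Section~\ref{sec:coeff} contains the algebraic resolutions, and in Section~\ref{sec:cells} we realize them by profinite $G$-spaces. Section~\ref{sec:duality} treats duality and surgery. In Section~\ref{sec:Etheory}, we verify the required dimension estimates for $\GG_n$ and deduce the theorems above.

\section{Discrete $G$-spectra and their chains}\label{sec:chains}

Let $G$ be a compact $p$-adic analytic group of dimension $d$. We first recall the properties of such groups that we use. We then define the cochains of a profinite $G$-space, and single out a category of discrete $G$-spectra in which the Hurewicz theorem can be applied. We work with $\infty$-categories, so limits and colimits of spectra are always derived, and we write $\map$ for mapping spectra.

\subsection{Compact $p$-adic analytic groups}\label{sec:groups}

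The following facts may be found in \cite{Lazard, DDMS, SW}.
\begin{itemize}
\item Closed subgroups and quotients of $G$ are compact $p$-adic analytic groups, and $G$ has finitely many conjugacy classes of finite $p$-subgroups.
\item The ring $\Lambda = \Lambda_G = \ZZ_p[[G]]$ is Noetherian and complete with respect to its Jacobson radical, which has finite index. In particular, its finitely generated projective modules satisfy the Krull-Schmidt theorem.
\item There is a uniform open normal subgroup $U$ of $G$. It is a torsion-free pro-$p$ group and a Poincar\'e duality group of dimension $d$. The ring $\Lambda_U$ has finite global dimension, and $H^*(U;\FF_p)$ is the exterior algebra on $H^1(U;\FF_p)$.
\end{itemize}
A complex of $\Lambda$-modules is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules.

\subsection{Cochains}

Let $\cV_G$ be the $p$-completion of the $\infty$-category of discrete $G$-spectra \cite[Secs.~2.3, 6.1]{BD}. It is a presentable stable $\infty$-category with a closed symmetric monoidal structure, and we denote its unit by $\one$. The underlying $p$-complete spectrum functor is conservative, symmetric monoidal, and preserves colimits. Restriction to a closed subgroup $H$ has a right adjoint $\CoInd_H^G$ \cite[Sec.~3.4]{BD}, which satisfies the projection formula.

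For a profinite $G$-set $T$, let $\cO(T)$ be the $p$-completion of $\Map^c(T,S)$. This is a commutative algebra in $\cV_G$, and $\cO(G/H) \simeq \CoInd_H^G \one$. A \emph{$G$-space} is a simplicial profinite $G$-set $Y$. We define
$$ \cO(Y) = \holim_\Delta \cO(Y_\bullet) \in \cV_G, $$
and we let $H_*(Y)$ be the homology of the complex $\ZZ_p[[Y_\bullet]]$. A \emph{homology equivalence} is a map which induces an isomorphism on these groups, or equivalently on continuous mod $p$ cohomology.

\begin{lem}\label{lem:cochains}
The functor $\cO$ inverts homology equivalences. It takes a pushout along a levelwise open and closed inclusion to a pullback.
\end{lem}

\begin{proof}
The functors $V \mapsto (V/p)^{hN}$, for $N$ open, preserve limits. They detect equivalences, because their colimit is $V/p$. By \cite[Thm.~3.2.1]{BD}, the spectrum $(\cO(Y)/p)^{hN}$ is the totalization of $\Map^c(N^\bullet \times Y_\bullet, S/p)$. The $E_2$-term of its Bousfield-Kan spectral sequence is the continuous cohomology of the Borel construction on $Y$, with coefficients in the finite $p$-groups $\pi_t(S/p)$. A homology equivalence induces an isomorphism of these $E_2$-terms, and hence an equivalence of totalizations. The second assertion holds in each simplicial degree.
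\end{proof}

\subsection{Chains}

It is convenient to reverse the arrows, so that cells are attached in the usual direction. We write $[Y]$ for $\cO(Y)$ regarded as an object of $\cV_G^{op}$. If $X \in \cV_G^{op}$ corresponds to $V \in \cV_G$, put
$$ |X| = \map([G], X) \simeq F(V, S_p). $$
More generally, $\map([G/F],X) \simeq |X|^{hF}$ for a finite subgroup $F$.

If the underlying spectrum of $V$ is a $p$-completed wedge of copies of $S$, then $|X|$ is a product of copies of $S_p$. Since $H\ZZ$ has finite type, $H\ZZ \wedge |X|$ is then the corresponding product of copies of $H\ZZ_p$. In particular, $H\ZZ \wedge |[T]| \simeq H\ZZ_p[[T]]$, and the ring spectrum $|[G]|$ is connective, with homology $\Lambda$. Therefore, for any $X$, we may regard
$$ C(X) = H\ZZ \wedge |X| $$
as an object of the derived category of $\Lambda$. Its homology is denoted $H_*(X)$.

\begin{defn}
Let $\cD_G \subset \cV_G^{op}$ be the full subcategory of objects $X$ such that
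\begin{enumerate}
\item the underlying spectrum of $V$ lies in the thick subcategory generated by the $p$-completed wedges of copies of $S$, and
\item $H_*(X)$ is a finitely generated $\Lambda$-module.
\end{enumerate}
An object is \emph{perfect} if it lies in the thick subcategory generated by $[G]$.
\end{defn}

The category $\cD_G$ is stable and contains $[G/H]$ for every closed $H$. For $X \in \cD_G$ the spectrum $|X|$ is bounded below, and we call $X$ \emph{$k$-connective} if $|X|$ is. In that case $\pi_k|X| = H_k(X)$. Since $\pi_0|[G]| = \Lambda$, each finitely generated projective module $J$ determines a summand $[J]$ of a finite sum of copies of $[G]$.

\begin{lem}\label{lem:chains}
$\quad$
\begin{enumerate}
\item An object $X$ of $\cD_G$ with $H_*(X) = 0$ is zero.
\item Suppose that $X \in \cD_G$ and that $C(X)$ is quasi-isomorphic to a bounded complex $J_*$ of finitely generated projective modules. Then $X$ has a filtration realizing $J_*$, with quotients $\Sigma^s[J_s]$. In particular, $X$ is perfect.
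\item An object $X$ of $\cV_G^{op}$ lies in $\cD_G$ if and only if $X \otimes [G/U]$ is perfect.
\end{enumerate}
\end{lem}

\begin{proof}
The mod $p$ homology of $|X|$ is the linear dual of that of $V$, since this holds for $p$-completed wedges of spheres. As $V$ is bounded below and $p$-complete, (1) follows.

For (2), let $J_a$ be the lowest term. The surjection $J_a \to H_a(X) = \pi_a|X|$ is induced by a map $\Sigma^a[J_a] \to X$. The chain complex of the cofiber is obtained from $J_*$ by deleting $J_a$. We conclude by induction and (1).

For (3), the underlying spectrum of $V \otimes \cO(G/U)$ is a finite wedge of copies of $V$, and $C(X \otimes [G/U]) \simeq \Lambda \otimes_{\Lambda_U} C(X)$. Now use (2) and the fact that $\Lambda_U$ is Noetherian of finite global dimension.
\end{proof}

\begin{defn}
A \emph{set of cells} is a finite disjoint union of orbits $G/F$, where each $F$ is a finite $p$-group. A \emph{cell filtration of dimension $k$} on $X \in \cD_G$ is a sequence
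$$ 0 = X_{-1} \to X_0 \to \cdots \to X_k = X $$
in which $X_s/X_{s-1}$ is a summand of $\Sigma^s[\Omega_s]$ for some set of cells $\Omega_s$. The quotients are allowed to be zero.
\end{defn}

\section{Coefficient systems}\label{sec:coeff}

In this section we construct algebraic resolutions of the trivial module. In order to realize them later, we require that they remain exact on the fixed points of every finite $p$-subgroup. They are built by downward induction on the subgroup, and Smith theory shows that each step needs only finitely many cells.

\subsection{Projective coefficient systems}

For a finite $p$-subgroup $F$, let $N(F)$ be its normalizer and let $W(F) = N(F)/F$. If $F'$ is another finite $p$-subgroup, then $(G/F')^F$ is a finite union of $W(F)$-orbits with finite stabilizers. Indeed, the orbit of $gF'$ is determined by the subgroup $g^{-1}Fg$ of $F'$.

Consider the $\ZZ_p$-linear category whose objects are the finite $p$-subgroups, and whose module of morphisms from $F$ to $F'$ is $\ZZ_p[[(G/F')^F]]$. A \emph{coefficient system} is a contravariant linear functor $M$ from this category to $\ZZ_p$-modules. Examples are the constant system $\ZZ_p$, and $F \mapsto H_*(Y^F)$ for a $G$-space $Y$. A system $M$ is finitely generated if and only if each $M(F)$ is finitely generated over $\Lambda_{W(F)}$. Hence subsystems of finitely generated systems are finitely generated.

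The representable system $P_F = \ZZ_p[[(G/F)^{(-)}]]$ satisfies $\Hom(P_F,M) = M(F)$. By a \emph{free} system we mean a finite sum of systems $P_F$, and by a \emph{projective} system we mean a summand of a free one. The groups $F$ which occur are its \emph{types}. A nonzero summand of $P_F$ is nonzero at $F$, and vanishes at every group not subconjugate to $F$. Thus $P_F$ and $P_{F'}$ have no common summand unless $F$ and $F'$ are conjugate. It follows from the Krull-Schmidt theorem that a stably free system is free.

\subsection{Smith theory}

\begin{lem}\label{lem:perfect}
Let $F$ be a finite $p$-subgroup, and let $P_* \to \ZZ_p$ be an augmented bounded complex of projective systems. Suppose that $P_*(F') \to \ZZ_p$ is a quasi-isomorphism for every finite $p$-subgroup $F'$ strictly containing $F$. Then the cone $K$ of $P_*(F) \to \ZZ_p$ is a perfect complex of $\Lambda_{W(F)}$-modules.
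\end{lem}

\begin{proof}
We first restrict to a nontrivial finite $p$-subgroup $F'/F$ of $W(F)$. Let $P_*^{sing} \subset P_*(F)$ be the sum of the subcomplexes $P_*(F'')$ with $F < F'' \le F'$. For a free system, these submodules come from closed subsets of a profinite set. They therefore generate a distributive lattice, and an intersection of them is the value at the subgroup generated by the groups involved. Moreover, $F'/F$ acts freely outside the union of these subsets, so the quotient by their sum is a projective profinite $\ZZ_p[F'/F]$-module. These statements pass to summands. By the Mayer-Vietoris sequence, $P_*^{sing} \to \ZZ_p$ is a quasi-isomorphism. Thus $K$ is quasi-isomorphic to the suspension of $P_*(F)/P_*^{sing}$.

Let $K^\vee = \Hom^c(K,\FF_p)$. We have shown that there is an integer $c$ such that
\begin{equation}\label{eq:finitevanish}
H^j(F_1; K^\vee) = 0 \quad \text{for $j > c$ and every finite $p$-subgroup $F_1 \le W(F)$}.
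\end{equation}
Let $W$ be a Sylow pro-$p$ subgroup of $W(F)$. It is open, of index prime to $p$, so it suffices to prove that $K$ is perfect over the local ring $\Lambda_W$. The terms of $K$ are finitely generated and torsion-free. By considering a minimal free resolution, we are reduced to showing that $H^j(W;K^\vee) = 0$ for large $j$.

We use Serre's construction \cite{SerreDisc}. Choose a uniform open normal subgroup $U'$ of $W$ and a finite free resolution of $\FF_p$ over $\FF_p[[U']]$. Its completed tensor induction to $W$ is a resolution of $\FF_p$ of finite length. The terms have the form $\FF_p[[T]]$, where $T$ is a profinite $W$-set on which $U'$ acts freely. (The Koszul signs are trivial if $p = 2$, and form a coboundary if $p$ is odd, since $W$ is a pro-$p$ group.) The group $H^j(W; \Map^c(T,K^\vee))$ is the group of sections of a sheaf on the profinite set $T/W$, whose stalks are the cohomology groups of the stabilizers with coefficients in $K^\vee$. The stabilizers are finite, so it vanishes for $j > c$ by (\ref{eq:finitevanish}). Since the resolution has finite length, $H^j(W;K^\vee)$ vanishes for large $j$.
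\end{proof}

\subsection{Resolutions of the constant system}

Let $\cF$ be either the set of all finite $p$-subgroups of $G$, or the set of nontrivial ones. Define
$$ \delta(\cF) = \max\{ k + \dim N(F_k) \: : \: F_0 < F_1 < \cdots < F_k \text{ in } \cF \}. $$
We write $\delta(G)$ for this number in the first case and $\delta'(G)$ in the second, with $\delta'(G) = -1$ if $G$ has no $p$-torsion.

\begin{defn}
We call $G$ \emph{fibered} if there is a continuous surjective homomorphism $\zeta : G \to \ZZ_p$ which is nonzero on the center of $G$.
\end{defn}

\begin{prop}\label{prop:algres}
There is an augmented complex $P_* \to \ZZ_p$ of projective systems with types in $\cF$, concentrated in degrees $0,\ldots,\delta(\cF)$, which is a quasi-isomorphism at every $F \in \cF$. If $G$ is fibered, the systems $P_s$ can be taken to be free.
\end{prop}

\begin{proof}
Let $\delta_F$ be the maximum above, taken over the chains with $F_0 = F$. We treat the conjugacy classes in $\cF$ one at a time, in order of decreasing cardinality. At the step $F$ we add summands of type $F$, in degrees at most $\delta_F$, to make the augmented complex exact at $F$. This does not change its values at the groups already treated.

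Let $P_*$ be the complex constructed before the step $F$. Put $W = W(F)$, and let $K$ be the cone of $P_*(F) \to \ZZ_p$. It is perfect by Lemma~\ref{lem:perfect}. Let $U'$ be a uniform open normal subgroup of $W$. Only types which strictly contain a conjugate of $F$ contribute to $P_*(F)$. Hence this complex lies in degrees less than $\delta_F$, and its terms are projective over $\Lambda_{U'}$. The $\Lambda_{U'}$-module $\ZZ_p$ has projective dimension $\dim N(F) \le \delta_F$. Therefore
$$ \Ext^j_{\Lambda_W}(K,\Lambda_W) \cong \Ext^j_{\Lambda_{U'}}(K,\Lambda_{U'}) = 0 \quad \text{for $j > \delta_F$}. $$
It follows that there is a quasi-isomorphism $J_* \to K$, where $J_*$ is a complex of finitely generated projective $\Lambda_W$-modules in degrees $0,\ldots,\delta_F$. Its components $J_s \to P_{s-1}(F)$ and $J_0 \to \ZZ_p$ make the systems
$$ P_s \oplus (P_F \otimes_{\Lambda_W} J_s) $$
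into an augmented complex. The value of this augmented complex at $F$ is the cone of $J_* \to K$, which is exact. This completes the step.

Now suppose that $G$ is fibered. We show inductively that $J_*$ can be taken to be free, with Euler characteristic zero. The rule
$$ \chi(M) = \sum_i (-1)^i [H_i(U';M) \otimes \QQ] $$
is an additive function on finitely generated $\Lambda_W$-modules, with values in the ring of $\QQ_p$-representations of $W/U'$. It is injective on $K_0(\Lambda_W) = K_0(\ZZ_p[W/U'])$, because a projective $\ZZ_p[W/U']$-module is determined by its character \cite[Sec.~16.1]{SerreRep}. By induction, $\chi(P_*(F)) = 0$. The map $\zeta$ induces a nonzero homomorphism $W \to \ZZ_p$. If $W^1$ is its kernel, the exact sequence
$$ 0 \to \ZZ_p[[W/W^1]] \to \ZZ_p[[W/W^1]] \to \ZZ_p \to 0 $$
shows that $\chi(\ZZ_p) = 0$. So the class of $J_*$ in $K_0(\Lambda_W)$ is zero. By adding contractible complexes, we can make $J_s$ free for $s < \delta_F$. The top term is then stably free, and hence free.
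\end{proof}

\section{Finite $G$-complexes}\label{sec:cells}

We now realize the resolutions of Section~\ref{sec:coeff}. Their differentials have coefficients in completed group rings, so the attaching maps cannot in general be found in the skeleton itself. We show that they can be found after enlarging the skeleton in a way that does not change the homology of any fixed point set.

\subsection{Attaching cells}

A map of $G$-spaces is a \emph{strong equivalence} if it is a homology equivalence on the fixed points of every finite $p$-subgroup.

\begin{lem}\label{lem:hurewicz}
Let $Y$ be a $G$-space, let $F$ be a finite $p$-subgroup, and let $k \ge 2$. Suppose that $Y^F$ is nonempty and that $\td{H}_i(Y^F) = 0$ for $i < k-1$. Given $x \in H_{k-1}(Y^F)$, there is a strong equivalence $Y \to \td{Y}$ and a map $\partial\Delta^k \to \td{Y}^F$ representing $x$.
\end{lem}

\begin{proof}
Put $X = Y^F$ and $W = W(F)$. Write $X$ as an inverse limit of levelwise finite $W$-spaces $X_i$, and let
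$$ \widehat{X} = \lim_{i,s} \, (\FF_p)_s X_i $$
be the limit of their Bousfield-Kan towers \cite{BK}. This is a $W$-space. It is the $p$-profinite completion of $X$ \cite{Morel}: it is a Kan complex whose homotopy groups are pro-$p$ groups, and $X \to \widehat{X}$ is a homology equivalence. By the Hurewicz theorem for pro-spaces \cite[Sec.~4]{AM}, the abelianization of its first nonzero homotopy group is its first nonzero reduced homology group. A nontrivial pro-$p$ group has nontrivial abelianization, so $\pi_{k-1}\widehat{X} \to H_{k-1}(X)$ is onto.

Let $EW$ be the contractible free $W$-space with $EW_s = W^{s+1}$, and let $\td{X}$ be the double mapping cylinder of
$$ X \leftarrow X \times EW \to \widehat{X} \times EW. $$
Then $x$ is represented by a map $\partial\Delta^k \to \td{X}$. The inclusion $X \subset \td{X}$ is a homology equivalence. It is levelwise open and closed, and $W$ acts freely on the complement. The relative chain complex $K$ is thus an acyclic, bounded below complex of projective profinite $\Lambda_W$-modules, so it is contractible.

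Let $\td{Y}$ be the pushout of
$$ Y \leftarrow G \times_{N(F)} X \to G \times_{N(F)} \td{X}. $$
The simplices not in $Y$ form the set $G/F \times_W (\td{X} - X)$. Since $W$ acts freely on the second factor, the relative chain complex of $(\td{Y}^{F'}, Y^{F'})$ is
$$ \ZZ_p[[(G/F)^{F'}]] \, \widehat{\otimes}_{\Lambda_W} K. $$
This is contractible for every $F'$.
\end{proof}

\begin{defn}
A \emph{finite $G$-complex of dimension $k$} is a sequence of $G$-spaces $\emptyset = Y_{(-1)} \to Y_{(0)} \to \cdots \to Y_{(k)} = Y$ with
$$ Y_{(s)} = \td{Y}_{(s-1)} \cup_{\Omega_s \times \partial\Delta^s} (\Omega_s \times \Delta^s), $$
where $\Omega_s$ is a set of cells and $Y_{(s-1)} \to \td{Y}_{(s-1)}$ is a strong equivalence.
\end{defn}

The homology of the fixed point sets of $Y$ is computed by a \emph{cellular complex} of free systems $P^Y_s = \ZZ_p[[\Omega_s^{(-)}]]$. By Lemma~\ref{lem:cochains}, there are pullback squares of commutative algebras in $\cV_G$
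\begin{equation}\label{eq:pullback}
\vcenter{\xymatrix{
\cO(Y_{(s)}) \ar[r] \ar[d] & \cO(\Omega_s) \ar[d] \\
\cO(Y_{(s-1)}) \ar[r] & F(S^{s-1}_+, \cO(\Omega_s)).
}}
\end{equation}
In particular, the objects $[Y_{(s)}]$ form a cell filtration of $[Y]$. The natural map $\ZZ_p[[Y_\bullet]] \to C([Y])$ is a quasi-isomorphism, by induction on $s$.

\subsection{Acyclic complexes}

\begin{thm}\label{thm:cells}
Let $G$ be a compact $p$-adic analytic group.
\begin{enumerate}
\item The object $\one$ of $\cD_G$ has a cell filtration of dimension $\delta(G)$.
\item There is a map $T \to \one$ with perfect cofiber, where $T$ has a cell filtration of dimension $\delta'(G)$.
\item If $G$ is fibered and $\delta(G) \ge 2$, there is a finite $G$-complex $Y$ of dimension $\delta(G)$ such that $Y \to \ast$ is a strong equivalence.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\cF$ consist of all finite $p$-subgroups in cases (1) and (3), and of the nontrivial ones in case (2). If $\cF$ is empty, then $\one$ is perfect by Lemmas~\ref{lem:perfect} and \ref{lem:chains}, and we take $T = 0$. Otherwise put $\delta = \delta(\cF)$.

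We first construct finite $G$-complexes $Y_{(k)}$ for all $k$, with cells of types in $\cF$, such that $Y_{(k)}^F$ is nonempty and has no reduced homology below degree $k$ for $F \in \cF$. Let $Y_{(0)}$ have one orbit $G/F$ for each conjugacy class in $\cF$. Given $Y_{(k-1)}$, the module $\td{H}_{k-1}(Y_{(k-1)}^F)$ is finitely generated over $\Lambda_{W(F)}$. If $k = 1$, we may take the generators to be differences of two points. If $k \ge 2$, we represent the generators by repeated use of Lemma~\ref{lem:hurewicz}. In either case we attach a cell $G/F \times \Delta^k$ for each generator and each conjugacy class $F$.

Let $P^Y_*$ be the union of the cellular complexes, and let $P_*$ be the complex of Proposition~\ref{prop:algres}. Both consist of projective systems with types in $\cF$, and both resolve $\ZZ_p$ at every $F \in \cF$. They are therefore chain homotopy equivalent over $\ZZ_p$. As $P_*$ vanishes above degree $\delta$, there is a splitting
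$$ P^Y_\delta = \partial(P^Y_{\delta+1}) \oplus B, $$
and $P_*$ is chain homotopy equivalent to the subcomplex
\begin{equation}\label{eq:trunc}
0 \to B \to P^Y_{\delta-1} \to \cdots \to P^Y_0 \to 0.
\end{equation}

In case (3), we may take $P_*$ to be free. Then $B$ is stably free, and hence free. The differential identifies $B$ with the system $H_{\delta-1}(Y_{(\delta-1)}^{(-)})$. We obtain $Y$ by attaching $\delta$-cells to $Y_{(\delta-1)}$ along a basis, using Lemma~\ref{lem:hurewicz}.

In cases (1) and (2), let $e$ be the projection of $P^Y_\delta$ onto $B$. The maps
$$ \ZZ_p[[\Omega_\delta^F]] = \pi_0 |[\Omega_\delta^F]| \to \pi_0 |[\Omega_\delta]|^{hF} = \pi_0\map([G/F],[\Omega_\delta]) $$
show that there is an endomorphism $\td{e}$ of $[\Omega_\delta]$ which induces $e$ on homology. The map from $\cO(\Omega_\delta)$ to the sum of the mapping telescopes of $\td{e}$ and $1 - \td{e}$ is an equivalence in $\cV_G$, as one sees on mod $p$ homology. Thus $[\Omega_\delta]$ has a summand with homology $B(1)$. Let $T$ be the pullback of its $\delta$-fold suspension along $[Y_{(\delta)}] \to \Sigma^\delta[\Omega_\delta]$. Then $T$ has a cell filtration of dimension $\delta$ and a map to $\one$, and $C(T)$ is the value of (\ref{eq:trunc}) at the trivial subgroup. In case (1), the map $T \to \one$ is an equivalence by Lemma~\ref{lem:chains}(1). In case (2), its cofiber is perfect by Lemmas~\ref{lem:perfect} and \ref{lem:chains}(2).
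\end{proof}

\begin{rmk}
Let $X$ be any discrete $G$-spectrum. Applying $(X \wedge -)^{hG}$ to (1) shows that, after $p$-completion, $X^{hG}$ has a finite tower whose layers are summands of finite products of spectra $X^{hF}$. The tower is natural in $X$. It applies, for instance, to every profinite Galois extension with group $G$.
\end{rmk}

\section{Duality}\label{sec:duality}

In this section we assume that $G$ is fibered, and that the adjoint representation of $G$ has trivial determinant. The second condition makes the Poincar\'e duality group $U$ orientable. We put $G^1 = \ker \zeta$. We show that the internal function object
$$ \DD V = F(V,\one) $$
of $\cV_G$ defines a duality on $\cD_G$, and that $[G/G^1]$ is a Lagrangian in $\one$. We then use surgery to lower the dimension of this Lagrangian.

\subsection{The dual of the free orbit}

Let $N$ run through the uniform subgroups $U^{p^i}$. Each $\cO(G/N)$ is dualizable and self-dual, and $\cO(G)$ is their colimit. Thus
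$$ \map_{\cV_G}(\cO(G),\one) \simeq \holim_N \one^{hN}, $$
where the limit is taken along the transfers. By Poincar\'e duality, the transfer $H^s(N^p;\FF_p) \to H^s(N;\FF_p)$ is an isomorphism for $s = d$ and is zero otherwise. It follows that, for a finite discrete $G$-module $M$ of $p$-power order,
$$ \lim_N H^s(N;M) \cong \begin{cases} M, & s = d, \\ 0, & s \ne d. \end{cases} $$
The isomorphism is given by the product with a generator of $\lim_N H^d(N;\ZZ_p) \cong \ZZ_p$. This generator is a class $\tau \in \pi_{-d}\holim_N \one^{hN}$.

\begin{lem}\label{lem:transfer}
Let $X$ be a discrete $G$-spectrum whose homotopy groups are finite $p$-groups. Then multiplication by $\tau$ is an isomorphism
$$ \pi_t X = \colim_N \pi_t X^{hN} \to \pi_{t-d} \holim_N X^{hN}. $$
\end{lem}

\begin{proof}
The descent spectral sequences for $X^{hN}$ consist of finite groups and have $d+1$ lines. We may therefore take their inverse limit, which is concentrated on the line $s = d$.
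\end{proof}

\begin{prop}\label{prop:duality}
$\quad$
\begin{enumerate}
\item The $\cO(G)$-module map $\Sigma^{-d}\cO(G) \to \DD\cO(G)$ determined by $\tau$ is an equivalence. Thus $\DD[G] \simeq \Sigma^d[G]$.
\item The functor $\DD$ preserves $\cD_G$ and its perfect objects, and the biduality map is an equivalence on $\cD_G$.
\item If $\Omega$ is a set of cells, the homology of $\DD[\Omega]$ is torsion-free and concentrated in degree $d$.
\end{enumerate}
\end{prop}

\begin{proof}
Applying Lemma~\ref{lem:transfer} to $S/p$, we see that $\tau$ identifies $\map(\cO(G),\one)$ with $\Sigma^{-d}S_p$. By the projection formula, $V \otimes \cO(G)$ is equivalent to the same object formed with the trivial action on $V$. Hence
$$ \map(V,\DD\cO(G)) \simeq F(V,\Sigma^{-d}S_p) \simeq \map(V,\Sigma^{-d}\cO(G)), $$
which proves (1).

We have $\DD(X \otimes [G/U]) \simeq \DD X \otimes [G/U]$. By Lemma~\ref{lem:chains}(3), the functor $\DD$ preserves $\cD_G$, and it is enough to check biduality for $\cO(G)$. The biduality map of any dual object is split injective. By (1), that of $\cO(G)$ is therefore an element of $\Lambda$ with a one-sided inverse. Since $\Lambda$ is Noetherian, it is a unit. Finally, (3) holds because $\Omega \times G/U$ is a finite union of free orbits.
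\end{proof}

Two consequences will be used repeatedly. If $X$ has a cell filtration of dimension $k$, then $\DD X$ is $(d-k)$-connective. If moreover $X'$ is built from objects $\Sigma^s[J]$ with $s \le k'$, then
\begin{equation}\label{eq:conn}
\map(X',\DD X) \simeq \map(X,\DD X') \text{ is $(d-k-k')$-connective.}
\end{equation}

The formula $\DD[J] \simeq \Sigma^d[J^*]$ defines a duality on finitely generated projective $\Lambda$-modules. It induces a duality on finite modules over the semisimple ring $\br{\Lambda} = \Lambda/\rad\Lambda$. For $X$ perfect, put
$$ \br{H}_*(X) = H_*(\br{\Lambda} \otimes^L_\Lambda C(X)). $$
Lemma~\ref{lem:chains}(2), applied to the minimal projective model of $C(X)$, gives a \emph{minimal filtration} of $X$. Its $s$th quotient is $\Sigma^s[J_s]$, where $J_s$ is the projective cover of $\br{H}_s(X)$. Any map of perfect objects can be made compatible with such filtrations, and the dual of a minimal filtration is minimal. We obtain natural isomorphisms
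\begin{equation}\label{eq:Hbar}
\br{H}_s(\DD X) \cong \br{H}_{d-s}(X)^*.
\end{equation}

\subsection{Lagrangians}

Given a map $a : X \to \one$ in $\cD_G$, let $X^\perp$ be the fiber of $\DD a : \one \to \DD X$. An \emph{isotropic structure} on $X$ is a nullhomotopy of the composite
$$ X \xrightarrow{a} \one \xrightarrow{\DD a} \DD X. $$
It determines a map $X \to X^\perp$, and we put
$$ R(X) = X^\perp/X \simeq \fib(\one/X \to \DD X). $$
We call $X$ a \emph{Lagrangian} if $R(X) = 0$. An isotropic structure restricts along any map $T \to X$. The maps $T \to X \to X^\perp \to T^\perp$ then show that
\begin{equation}\label{eq:threestep}
\text{$R(T)$ has a filtration with quotients $X/T$, $R(X)$, and $\DD(X/T)$.}
\end{equation}

\begin{lem}\label{lem:lagrangian}
The object $L = [G/G^1]$ over $\one$ admits an isotropic structure, and it is a Lagrangian with respect to every such structure.
\end{lem}

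\begin{proof}
We begin in $\cV_G$. Put $\cO = \cO(G/G^1)$, and let $\psi$ be the algebra automorphism given by translation by $1 \in \ZZ_p = G/G^1$. There is a cofiber sequence
\begin{equation}\label{eq:circle}
\Sigma^{-1}\cO \xrightarrow{\partial} \one \xrightarrow{u} \cO \xrightarrow{\psi-1} \cO,
\end{equation}
where $u$ is the unit. Let $\phi : \Sigma^{-1}\cO \to \DD\cO$ be adjoint to the multiplication followed by $\partial$. Then $\DD u \circ \phi = \partial$. Since $\partial\psi = \partial$, there is a map of cofiber sequences
$$
\xymatrix@C+2em{
\Sigma^{-1}\cO \ar[r]^{\psi-1} \ar[d]_\phi & \Sigma^{-1}\cO \ar[r]^-{\partial} \ar[d]^\phi & \one \ar[d]^g \\
\DD\cO \ar[r]_{\DD\psi^{-1}-1} & \DD\cO \ar[r]_-{\DD u} & \one.
}
$$
We have $g\partial = \partial$, so $g - 1 = ru$ for some $r : \cO \to \one$. On mod $p$ homology, $r$ is a translation invariant functional on $\Map^c(\ZZ_p,\FF_p)$. Such a functional is zero, because $\psi - 1$ is onto. Hence $g$ is an equivalence, and so is the induced endomorphism of the cofiber of $\phi$.

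Choose a central element $z$ which topologically generates a pro-$p$ group and has $\zeta(z) = p^k$ for some $k$. It acts on $\cO$ as $\psi^{\pm p^k}$, and on $\DD\cO$ as the dual of the inverse of this map. The mod $p$ homotopy groups of any object of $\cV_G$ are discrete $G$-modules, so $z-1$ acts locally nilpotently on them. It follows that $\psi-1$ and $\DD\psi^{-1}-1$ are locally nilpotent on mod $p$ homotopy. The same is then true of the endomorphism of the cofiber of $\phi$, so this cofiber is zero. By (\ref{eq:circle}), the object $L$ is a Lagrangian for one isotropic structure.

If we change the nullhomotopy, the equivalence $\Sigma L \simeq \one/L \to \DD L$ changes by a map which factors through $\Sigma(\psi-1)$. On the homology $\ZZ_p[[\psi-1]]$, this adds an element of the maximal ideal to a unit. The result is again an equivalence.
\end{proof}

\subsection{Surgery}

We recall the facts about algebraic surgery that we need (\cite{Ranicki}; see \cite{CalmesI, CalmesII} for stable $\infty$-categories). The spectrum of \emph{symmetric forms} on $X \in \cD_G$ is $\map(X,\DD X)^{h\Sigma_2}$. For $p$ odd, its homotopy groups are the $\Sigma_2$-invariants in $\pi_*\map(X,\DD X)$. A \emph{Poincar\'e object} is an object $M$ with a symmetric form whose underlying map is an equivalence. The unit $\one$ is an example. Orthogonals, isotropic structures, and Lagrangians in $M$ are defined as above, and we call them \emph{symmetric} if the nullhomotopy is one of symmetric forms.

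Let $T \to M$ have a symmetric isotropic structure. Then $T^\perp/T$ is a Poincar\'e object, and $M \leftarrow T^\perp \to T^\perp/T$ is a cobordism. Since cobordisms compose by pullback, we have the first of the following statements.
\begin{enumerate}
\item[(S1)] The pullback to $T^\perp$ of a symmetric Lagrangian in either $M$ or $T^\perp/T$ is a symmetric Lagrangian in the other.
\item[(S2)] If the structure on $T$ is restricted from a symmetric Lagrangian $L \to M$, then $L/T$ is a symmetric Lagrangian in $T^\perp/T$.
\end{enumerate}
To see (S2), recall that the form on $T^\perp/T$ is given by the restricted form on $T^\perp$, together with the tautological nullhomotopy of its pairing with $T$. The map $L \to T^\perp$ is defined by the nullhomotopy on $L$, which therefore trivializes the form on $L/T$. The cofiber of $L/T \to T^\perp/T$ is
$$ \fib(M/L \to \DD T) \simeq \fib(\DD L \to \DD T) \simeq \DD(L/T), $$
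as required.

\begin{lem}\label{lem:half}
Let $p$ be odd and put $m = \lfloor d/2 \rfloor$. Let $M$ be a connective perfect Poincar\'e object which has a perfect symmetric Lagrangian. Then $M$ has a symmetric Lagrangian with a filtration whose quotients are $\Sigma^s[J_s]$, for $0 \le s \le m$.
\end{lem}

\begin{proof}
Let $\{M_s\}$ be a minimal filtration, and let $T = M_k$, where $k$ is the largest integer less than $d/2$. By (\ref{eq:conn}), the object $T$ has a symmetric isotropic structure. The map $M \to M/T$ is an isomorphism on $\br{H}_s$ for $s \ge d/2$. By (\ref{eq:Hbar}), the map $M \simeq \DD M \to \DD T$ is an isomorphism on $\br{H}_s$ for $s > d/2$. The groups $\br{H}_s$ of the targets vanish in the remaining degrees. Hence $\br{H}_*(T^\perp/T)$ is concentrated in degree $d/2$. If $d$ is odd, $T$ is the desired Lagrangian.

If $d = 2m$, then $T^\perp/T \simeq \Sigma^m[\Pi]$, where $\Pi$ is a projective module with a nonsingular hermitian or skew-hermitian form. By (S1), there is a perfect Lagrangian $K \to \Sigma^m[\Pi]$. The exact sequence
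$$ \br{H}_m(K) \to \br{\Lambda} \otimes_\Lambda \Pi \to \br{H}_m(K)^* $$
shows that $\br{\Lambda} \otimes_\Lambda \Pi$ has a submodule equal to its orthogonal complement. Since $\br{\Lambda}$ is semisimple and $2$ is invertible, the reduced form is hyperbolic. Equivalently, it has a skew-adjoint endomorphism whose square is $1$.

Lift this endomorphism to a skew-adjoint $x \in \End(\Pi)$. The binomial series for $(x^2)^{-1/2}$ converges, and $x(x^2)^{-1/2}$ is skew-adjoint with square $1$. Its $(+1)$-eigenspace $\Pi_0$ is a summand equal to its orthogonal complement. Therefore $\Sigma^m[\Pi_0]$ is a symmetric Lagrangian in $\Sigma^m[\Pi]$. By (S1), its pullback to $T^\perp$ is a symmetric Lagrangian in $M$, and this is an extension of $\Sigma^m[\Pi_0]$ by $T$.
\end{proof}

\begin{lem}\label{lem:merge}
Let $T \to X \to K$ be a cofiber sequence. Suppose that $T$ has a cell filtration, and that $K$ has a filtration with quotients $\Sigma^s[J_s]$, for $s \ge 0$. Then $X$ has a cell filtration with quotients $T_s/T_{s-1} \oplus \Sigma^s[J_s]$.
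\end{lem}

\begin{proof}
Let $X'_s$ be the pullback of $K_s$ to $X$. Suppose that we have constructed $T_{s-1} \to X_{s-1} \to X'_{s-1}$, with $X'_{s-1}/X_{s-1} \simeq T/T_{s-1}$. This quotient is $s$-connective, so the attaching map $\Sigma^{s-1}[J_s] \to X'_{s-1}$ lifts to $X_{s-1}$. Define $X_s$ by attaching this cell to $X_{s-1} \cup_{T_{s-1}} T_s$.
\end{proof}

\begin{thm}\label{thm:surgery}
Put $m = \lfloor d/2 \rfloor$, and suppose that $\delta'(G^1) \le m-1$. If $p = 2$ and $d$ is odd, suppose also that $G$ has no $2$-torsion.
\begin{enumerate}
\item There is an isotropic object $X \to \one$ with a cell filtration of dimension less than $d/2$, such that $R(X) = 0$ if $d$ is odd, and $R(X) \simeq \Sigma^m[\Pi]$ with $\Pi \cong \Pi^*$ if $d$ is even.
\item If $p$ is odd, $\one$ has a Lagrangian with a cell filtration of dimension $m$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:cells}(2) to $G^1$, and then apply $\CoInd_{G^1}^G$, which takes $[G^1/F]$ to $[G/F]$. We obtain a map $T \to L = [G/G^1]$ with perfect cofiber, where $T$ has a cell filtration of dimension $m-1$. By Lemma~\ref{lem:lagrangian}, the object $L$ is a Lagrangian. If $p$ is odd, the symmetric form on $L$ is null because its underlying map is, so we may take $L$ to be a symmetric Lagrangian. Give $T$ the restricted structure. By (\ref{eq:threestep}), the object $R(T)$ is an extension of $\DD(L/T)$ by $L/T$, so it is perfect. It is connective, being the fiber of $\one/T \to \DD T$.

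\emph{The case of odd $p$.} By (S2), Lemma~\ref{lem:half} applies to $R(T)$. Let $K$ be the Lagrangian that it provides, and let $X'$ be the pullback of $K$ to $T^\perp$. By (S1), this is a Lagrangian in $\one$. By Lemma~\ref{lem:merge}, it has a cell filtration of dimension $m$, with top quotient $\Sigma^m[J_m]$. This proves (2), and also (1) when $d$ is odd. If $d$ is even, take $X = X'_{m-1}$. By (\ref{eq:threestep}), we have $R(X) \simeq \Sigma^m[J_m \oplus J_m^*]$.

\emph{The case $p = 2$ with $d$ odd.} Here $\one$ is perfect. The first paragraph of the proof of Lemma~\ref{lem:half} applies to $M = \one$ if the word ``symmetric'' is omitted, and this proves (1).

\emph{The case $p = 2$ with $d = 2m$.} Attach to $T$ finitely many cells $\Sigma^s[G]$ with $s \le m-1$, so as to obtain $T \to X \to \one$ with $\one/X$ $m$-connective. By Lemma~\ref{lem:merge}, the object $X$ has a cell filtration of dimension $m-1$. The fiber of
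$$ \map(X,\DD X) \to \map(T,\DD T) $$
is built from $\map(X/T,\DD X)$ and $\map(T,\DD(X/T))$, which are $2$-connective by (\ref{eq:conn}). So the isotropic structure extends to $X$. By (\ref{eq:threestep}), the object $R(X)$ is perfect, and its class in $K_0(\Lambda)$ is $y + y^*$, where $y$ is the difference of the classes of $L/T$ and $X/T$. Both $R(X)$ and $\DD R(X)$ are fibers of maps $\one/X \to \DD X$, so both are $m$-connective. By (\ref{eq:Hbar}), we have $R(X) \simeq \Sigma^m[\Pi]$. The modules $\Pi$ and $\Pi^*$ have the same class in $K_0(\Lambda)$, and are therefore isomorphic.
\end{proof}

\section{Applications to Morava $E$-theory}\label{sec:Etheory}

We now specialize to the Morava stabilizer group. We first estimate the numbers $\delta$ and $\delta'$. We then describe the functor from discrete $G$-spectra to $K(n)$-local spectra, and use it to prove the theorems stated in the Introduction.

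\subsection{Finite subgroups}

Let $Z$ be the central subgroup $\{\pm1\}$ of $\GG_n$ if $p = 2$, and the trivial subgroup if $p$ is odd. Let $\mathbf{D}$ be the central division algebra over $\QQ_p$ of invariant $1/n$. Then $\MS_n$ is the group of units of the maximal order of $\mathbf{D}$, and $\GG_n \cong \mathbf{D}^\times/p^\ZZ$. The Lie algebra is $\mathbf{D}$, and conjugation has determinant $1$. The reduced norm, followed by a projection $\QQ_p^\times/p^\ZZ \to \ZZ_p$, shows that $\GG_n/Z$ and $\MS_n/Z$ are fibered.

\begin{lem}\label{lem:estimates}
Let $n \ge 2$.
\begin{enumerate}
\item We have $\delta(\GG_n/Z) = n^2$.
\item Let $G = \GG_n$ if $p$ is odd, and $G = \MS_n/Z$ if $p = 2$. Then $\delta'(G^1) \le \lfloor n^2/2 \rfloor - 1$. If $p = 2$ and $n$ is odd, $G$ has no $2$-torsion.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be a finite $p$-subgroup of $\GG_n$ which strictly contains $Z$, and write $|F/Z| = p^r$. The preimage of $F$ in $\mathbf{D}^\times$ spans a division subalgebra of some dimension $\ell \ge 2$. The Lie algebra of $N(F)$ is the centralizer of this subalgebra. By the double centralizer theorem,
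$$ \dim N(F) = n^2/\ell. $$
Let $v$ be the $p$-adic valuation of $n$. The group $F_0 = F \cap \MS_n$ is a finite $p$-subgroup of a division algebra, so it is cyclic or generalized quaternion. If it has an element of order $p^a > 1$, then $(p-1)p^{a-1}$ divides both $n$ and $\ell$. The quotient $F/F_0$ embeds in $\ZZ/n$ by the valuation, and $\ell \ge p$ if it is nontrivial. It follows that $r \le 2v+1$.

For (1), we must show that $n^2/\ell + r \le n^2$. If $n \ge 3$ or $p$ is odd, this holds because $2v+1 \le n^2/2$. Let $n = p = 2$. If $\ell = 4$, then $r \le 3$. If $\ell = 2$, then $F_0$ is cyclic and $r \le 2$. In both cases the inequality holds.

For (2), passing to $G^1$ lowers the dimension of each normalizer by one, and a chain of nontrivial subgroups ending at $F/Z$ has at most $r-1$ steps. We must therefore show that
$$ n^2/\ell + r - 1 \le n^2/2. $$
This is clear if $r = 1$, so let $r \ge 2$. If $p$ is odd, then $\ell \ge 3$, and $n$ is divisible by $p(p-1)$ or by $p^2$. Thus $n \ge 6$ and $r - 1 \le 2v \le n^2/6$. If $p = 2$, then $F = F_0$ is nonabelian or has an element of order $8$. Thus $\ell \ge 4$ and $r - 1 \le v \le n^2/4$. The last assertion holds because $\MS_n$ has no element of order $4$ when $p = 2$ and $n$ is odd.
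\end{proof}

\subsection{Passage to $K(n)$-local spectra}

We use the following results of \cite[Secs.~7, 8]{BD}. The discrete $\GG_n$-spectrum $F_n = \colim_N E_n^{hN}$, with $N$ open and normal, is a consistent profaithful $K(n)$-local profinite Galois extension of $S_{K(n)}$. For $H$ closed, $E_n^{hH}$ is the $K(n)$-localization of $F_n^{hH}$, and also of the colimit of the $E_n^{hN}$ over the open subgroups $N \ge H$. It agrees with the spectrum constructed in \cite{DH}.

For a closed subgroup $H$, define an exact lax symmetric monoidal functor from $\cV_H$ to $K(n)$-local $E_n^{hH}$-modules by
$$ \Phi(V) = ((F_n \wedge V)^{hH})_{K(n)}. $$
By Shapiro's Lemma \cite[Lem.~3.4.2]{BD}, we have $\Phi(\cO(H/K)) \simeq E_n^{hK}$ for every closed $K \le H$. The projection formula shows that $\Phi(V) \simeq \Phi(\CoInd_H^{\GG_n}V)$. If $Z \le H$, we also apply $\Phi$ to objects of $\cV_{H/Z}$, by letting $Z$ act trivially. We regard $\Phi$ as a contravariant functor on $\cD_H$ and $\cD_{H/Z}$.

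Let $N$ be an open normal subgroup of $H$. Then $E_n^{hN}$ is a faithful $H/N$-Galois extension of $E_n^{hH}$, and is dualizable over it \cite[Props.~6.3.5, 6.3.7, Thm.~7.2.1]{BD}. The spectrum $\Phi(V \otimes \cO(H/N))$ is an $E_n^{hN}$-module with a semilinear $H/N$-action, whose homotopy fixed points are $\Phi(V)$. Galois descent for modules (see \cite{Mathew}) gives an equivalence
\begin{equation}\label{eq:descent}
(\Phi(V) \wedge_{E_n^{hH}} E_n^{hN})_{K(n)} \simeq \Phi(V \otimes \cO(H/N)).
\end{equation}

\begin{lem}\label{lem:exact}
Let $0 = X_{-1} \to X_0 \to \cdots \to X_k = [\GG_n/H]$ be a sequence in $\cD_{\GG_n}$. Suppose that the homology of $X_s/X_{s-1}$ is torsion-free and concentrated in degree $s$. Then $\{\Phi(X_s)\}$ is a resolution of $E_n^{hH}$.
\end{lem}

\begin{proof}
The natural map
$$ (E_n \wedge \Phi(V))_{K(n)} \to (E_n \wedge V)_{K(n)} $$
is an equivalence for $V = \cO(\GG_n)$, by the Galois condition \cite[Prop.~6.2.4]{BD}. It is therefore an equivalence for all perfect objects. By Lemma~\ref{lem:chains}(3), equivalence (\ref{eq:descent}), and faithfulness, it is an equivalence on all of $\cD_{\GG_n}$.

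Let $V^s \in \cV_{\GG_n}$ correspond to $\Sigma^{-s}(X_s/X_{s-1})$. Its underlying spectrum is $p$-complete and bounded below, with mod $p$ homology in degree zero, so it is a $p$-completed wedge of spheres. The sequence
$$ 0 \to \cO(\GG_n/H) \to V^0 \to \cdots \to V^k \to 0 $$
is exact on mod $p$ homology, by the spectral sequence of the filtration. It is thus split exact in the homotopy category of spectra, and remains exact after applying $\pi_*(E_n \wedge -)_{K(n)}$.
\end{proof}

\begin{lem}\label{lem:Phidual}
Let $H$ be $\GG_n$ or $\MS_n$, and put $G = H/Z$ and $A = E_n^{hH}$. For $X \in \cD_G$, the natural map
$$ \Phi(\DD X) \to F_A(\Phi(X),A) $$
is an equivalence.
\end{lem}

\begin{proof}
By (\ref{eq:descent}), the map for $X \otimes [G/U]$ is obtained from the map for $X$ by smashing with a faithful dualizable $A$-module. By Lemma~\ref{lem:chains}(3), it therefore suffices to treat $X = [G]$.

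Let $N$ run through the preimages in $H$ of the subgroups $U^{p^i}$ of $G$. The trace pairing identifies $E_n^{hN}$ with its dual \cite[Prop.~6.4.7]{Rognes}. Since $\Phi([G]) = E_n^{hZ}$ is the $K(n)$-local colimit of these spectra,
$$ F_A(E_n^{hZ},A) \simeq \holim_N E_n^{hN}, $$
where the limit is taken along the transfers (compare \cite[Thm.~7.3.1]{BD}). By Proposition~\ref{prop:duality}(1), the map in question is the $E_n^{hZ}$-module map
$$ \Sigma^{-n^2}E_n^{hZ} \to \holim_N E_n^{hN} $$
given by multiplication by $\tau$.

Smash with a finite spectrum $M$ of type $n$. By \cite[Thm.~7.2.1]{BD}, the spectrum $E_n^{hZ} \wedge M$ is a discrete $G$-spectrum whose $N/Z$-homotopy fixed points are $E_n^{hN} \wedge M$. Its homotopy groups are finite, because the homotopy fixed point spectral sequence for $Z$ has finite entries and a horizontal vanishing line at a finite page \cite{DH, Rognes}. The result now follows from Lemma~\ref{lem:transfer}.
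\end{proof}

\subsection{Finite resolutions}

\begin{thm}\label{thm:main}
For every $n \ge 1$ and every prime $p$, the spectrum $S_{K(n)}$ has a resolution $\{Q_s\}$ of length $n^2$ in which each layer $\cE^s$ is a finite product of spectra $E_n^{hF}$, with $F$ a finite $p$-subgroup of $\GG_n$. It is a tower of commutative $S$-algebras, and there are equivalences of commutative $S$-algebras
$$ Q_s \simeq Q_{s-1} \times_{F(S^{s-1}_+,\, \cE^s)} \cE^s. $$
\end{thm}

\begin{proof}
For $n = 1$, the group $\GG_1/Z$ is procyclic, and it is classical that $S_{K(1)}$ is the homotopy equalizer of the identity and a generator, acting on $E_1^{hZ}$.

Let $n \ge 2$. By Lemma~\ref{lem:estimates}(1) and Theorem~\ref{thm:cells}(3), there is a finite $\GG_n/Z$-complex $Y$ of dimension $n^2$ which has the homology of a point. Put
$$ Q_s = \Phi(\cO(Y_{(s)})), \qquad \cE^s = \Phi(\cO(\Omega_s)). $$
Each $\cE^s$ is a product of the stated form. By Lemma~\ref{lem:cochains}, we have $Q_{n^2} \simeq \Phi(\one) \simeq S_{K(n)}$. Since $\Phi$ is exact and lax symmetric monoidal, it takes the squares (\ref{eq:pullback}) to the required pullback squares. The tower is a resolution by Lemma~\ref{lem:exact}.
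\end{proof}

\begin{prop}\label{prop:optimal}
Suppose that $S_{K(n)}$ has a resolution of length $k$ whose layers are summands of finite products of suspensions of spectra $E_n^{hF}$, with $F$ finite. Then $k \ge n^2$.
\end{prop}

\begin{proof}
The Morava module of $E_n^{hF}$ is $\Map^c(\GG_n/F,(E_n)_*)$, which is flat over $(E_n)_*$. The finite exact sequence of Morava modules therefore remains exact modulo the maximal ideal $\mathfrak{m}$. Let $U$ be a uniform open normal subgroup of $\GG_n$ which acts trivially on $(E_n)_*/\mathfrak{m}$. Since $U$ acts freely on $\GG_n/F$, we obtain a $U$-acyclic resolution of $(E_n)_*/\mathfrak{m}$ of length $k$. But $H^{n^2}(U;\FF_p) \ne 0$.
\end{proof}

\begin{thm}\label{thm:closed}
Let $H$ be a closed subgroup of $\GG_n$. Then $E_n^{hH}$ has a resolution of length $\delta(H)$ whose layers are summands of finite products of spectra $E_n^{hF}$, with $F$ a finite $p$-subgroup of $H$.
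\end{thm}

\begin{proof}
Apply $\CoInd_H^{\GG_n}$ to the filtration of Theorem~\ref{thm:cells}(1), and use Lemma~\ref{lem:exact}.
\end{proof}

\subsection{Duality resolutions}

Let $H = \GG_n$ if $p$ is odd, and $H = \MS_n$ if $p = 2$. As in the Introduction, put $A = E_n^{hH}$ and $D = F_A(-,A)$.

\begin{thm}\label{thm:dual}
Let $n \ge 2$ and $d = n^2$.
\begin{enumerate}
\item The spectrum $A$ has a resolution $\{Q_s\}$ of length $d$ by $A$-modules, with $\cE^{d-s} \simeq \Sigma^d D\cE^s$. For $s \le d/2$, the layer $\cE^s$ is a summand of a finite product of spectra $E_n^{hF}$ with $F$ finite. If $\eta_s : A \to Q_s$ denotes the projection, there are cofiber sequences
$$ DQ_s \xrightarrow{D\eta_s} A \xrightarrow{\eta_{d-1-s}} Q_{d-1-s}, \qquad s < d/2. $$
\item If $p$ is odd, there is a cofiber sequence
$$ DQ \xrightarrow{D\eta} S_{K(n)} \xrightarrow{\eta} Q, $$
where $Q$ has a tower of length $\lfloor d/2 \rfloor$ whose layers are summands of finite products of spectra $E_n^{hF}$ with $F$ finite.
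\end{enumerate}
\end{thm}

\begin{proof}[Proof of part (1)]
By Lemma~\ref{lem:estimates}(2), Theorem~\ref{thm:surgery} applies to $G = H/Z$. Let $X$ be the isotropic object of part (1) of that theorem. Let $k$ be the largest integer less than $d/2$, so that $X = X_k$. Consider the sequence
$$ X_0 \to \cdots \to X_k \to X_k^\perp \to X_{k-1}^\perp \to \cdots \to X_{-1}^\perp = \one. $$
Define a filtration $\{M_s\}$ of $\one$ by
$$ M_s = X_s, \qquad M_{d-1-s} = X_s^\perp \qquad (-1 \le s \le k). $$
If $d$ is odd, the two definitions of $M_k$ agree because $R(X) = 0$. If $d = 2m$, the middle quotient $M_m/M_{m-1}$ is $R(X) \simeq \Sigma^m[\Pi]$, with $\Pi \cong \Pi^*$. In both cases
$$ M_{d-s}/M_{d-s-1} \simeq \DD(M_s/M_{s-1}) $$
for all $s$. By Proposition~\ref{prop:duality}(3), the homology of $M_s/M_{s-1}$ is torsion-free and concentrated in degree $s$. This remains true after we let $Z$ act trivially and coinduce along the finite index inclusion $H \le \GG_n$. By Lemma~\ref{lem:exact}, the spectra $Q_s = \Phi(M_s)$ form a resolution of $A$.

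By Lemma~\ref{lem:Phidual}, we have
$$ \Sigma^{s-d}\cE^{d-s} \simeq D(\Sigma^{-s}\cE^s), $$
which is the stated symmetry. The cofiber sequences are obtained by applying $\Phi$ to $X_s^\perp \to \one \to \DD X_s$.
\end{proof}

\begin{proof}[Proof of part (2)]
Let $a : X \to \one$ be the Lagrangian of Theorem~\ref{thm:surgery}(2), and put $Q = \Phi(X)$ and $\eta = \Phi(a)$. The cell filtration of $X$ gives the tower for $Q$. By Lemma~\ref{lem:Phidual}, the functor $\Phi$ takes the cofiber sequence
$$ X \xrightarrow{a} \one \xrightarrow{\DD a} \DD X $$
to the required one.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem{BB} T.~Barthel and A.~Beaudry, \emph{Chromatic structures in stable homotopy theory}, in Handbook of homotopy theory, CRC Press, 2020; arXiv:1901.09004.

\bibitem{Beaudry} A.~Beaudry, \emph{The algebraic duality resolution at $p=2$}, Algebr. Geom. Topol. \textbf{15} (2015).

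\bibitem{BBH} A.~Beaudry, I.~Bobkova, and H.-W.~Henn, \emph{The duality resolution at $n=p=2$}, Math. Z. (2025).

\bibitem{BGHS} A.~Beaudry, P.~G. Goerss, M.~J. Hopkins, and V.~Stojanoska, \emph{Dualizing spheres for compact $p$-adic analytic groups and duality in chromatic homotopy}, Invent. Math. \textbf{229} (2022).

\bibitem{Behrens} M.~Behrens, \emph{A modular description of the $K(2)$-local sphere at the prime $3$}, Topology \textbf{45} (2006).

\bibitem{BD} M.~Behrens and D.~G. Davis, \emph{The homotopy fixed point spectra of profinite Galois extensions}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem{BG} I.~Bobkova and P.~G. Goerss, \emph{Topological resolutions in $K(2)$-local homotopy theory at the prime $2$}, J. Topol. \textbf{11} (2018).

\bibitem{BK} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

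\bibitem{Brown} K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in Math. 87, Springer, 1982.

\bibitem{CalmesI} B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus, and W.~Steimle, \emph{Hermitian $K$-theory for stable $\infty$-categories I: Foundations}, Selecta Math. \textbf{29} (2023).

\bibitem{CalmesII} \bysame, \emph{Hermitian $K$-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

\bibitem{Clausen} D.~Clausen, \emph{Duality and linearization for $p$-adic Lie groups}, preprint, 2025.

\bibitem{DH} E.~S. Devinatz and M.~J. Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology \textbf{43} (2004).

\bibitem{DDMS} J.~D. Dixon, M.~P.~F. du Sautoy, A.~Mann, and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

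\bibitem{GHMR} P.~Goerss, H.-W. Henn, M.~Mahowald, and C.~Rezk, \emph{A resolution of the $K(2)$-local sphere at the prime $3$}, Ann. of Math. \textbf{162} (2005).

\bibitem{Henn} H.-W. Henn, \emph{On finite resolutions of $K(n)$-local spheres}, in Elliptic cohomology, London Math. Soc. Lecture Note Ser. 342, Cambridge University Press, 2007.

\bibitem{HennMini} \bysame, \emph{A mini-course on Morava stabilizer groups and their cohomology}, arXiv:1702.05033.

\bibitem{HennCent} \bysame, \emph{The centralizer resolution of the $K(2)$-local sphere at the prime $2$}, in Homotopy theory: tools and applications, Contemp. Math. 729, Amer. Math. Soc., 2019.

\bibitem{Lazard} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem{Luck} W.~L\"uck, \emph{The type of the classifying space for a family of subgroups}, J. Pure Appl. Algebra \textbf{149} (2000).

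\bibitem{Mathew} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. \textbf{291} (2016).

\bibitem{Morel} F.~Morel, \emph{Ensembles simpliciaux profinis et interpr\'etation g\'eom\'etrique du foncteur $T$}, Bull. Soc. Math. France \textbf{124} (1996).

\bibitem{Ranicki} A.~Ranicki, \emph{The algebraic theory of surgery I. Foundations}, Proc. London Math. Soc. \textbf{40} (1980).

\bibitem{Rognes} J.~Rognes, \emph{Galois extensions of structured ring spectra}, Mem. Amer. Math. Soc. \textbf{192} (2008), no.~898.

\bibitem{SerreDisc} J.-P. Serre, \emph{Cohomologie des groupes discrets}, in Prospects in mathematics, Ann. of Math. Studies 70, Princeton University Press, 1971.

\bibitem{SerreRep} \bysame, \emph{Linear representations of finite groups}, Graduate Texts in Math. 42, Springer, 1977.

\bibitem{Strickland} N.~P. Strickland, \emph{Gross-Hopkins duality}, Topology \textbf{39} (2000).

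\bibitem{Symonds} P.~Symonds, \emph{Permutation complexes for profinite groups}, Comment. Math. Helv. \textbf{82} (2007).

\bibitem{SW} P.~Symonds and T.~Weigel, \emph{Cohomology of $p$-adic analytic groups}, in New horizons in pro-$p$ groups, Progr. Math. 184, Birkh\"auser, 2000.

\end{thebibliography}

\end{document}
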